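# The Higher Syzygies of the Coinvariants of the Quantum General Linear Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The coinvariants of $\mathcal O_q(GL_t)$ in $\mathcal O_q(M_{m,t})\otimes\mathcal O_q(M_{t,n})$ form a quantum determinantal ring. For large $m,n$, we determine exactly how far the degrees of its syzygies grow, over any field in which $q$ has finite quantum characteristic at least $t+2$. The case $q=1$ covers generic determinantal ideals in characteristic $p\ge t+2$. Specializing from roots of unity, we show that for every prime $p$ and every $t$ their Betti numbers differ from those in characteristic zero. We also decide which homology groups of chessboard complexes, below the top one, vanish modulo each odd prime, and show that every prime occurs as torsion.

## Introduction

The two fundamental theorems of invariant theory give generators and relations for the invariants of $GL_t$ on pairs of matrices: they form the coordinate ring of the variety of $m\times n$ matrices of rank at most $t$. Both theorems are independent of the base field. The next question, which goes back to Hilbert, asks for the higher syzygies. Lascoux found them in characteristic zero, and Hashimoto discovered that the answer changes in characteristic $3$. In positive characteristic the problem is open.

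Goodearl, Lenagan and Rigal [11] proved the quantum First Fundamental Theorem, and Goodearl and Lenagan [10] the Second, for an arbitrary field $K$ and arbitrary $q\in K^\times$. Together these identify the coinvariants with
$$D_t=A/\mathcal I_{t+1},\qquad A=\mathcal O_q(M_{m,n}),$$
where $\mathcal I_{t+1}$ is generated by the $(t+1)\times(t+1)$ quantum minors. The main theorem of this paper, Theorem 4.3, locates the syzygies of highest degree of $D_t$.

Let $\ell$ be the *quantum characteristic*, the least positive integer with $1+q^2+\dots+q^{2(\ell-1)}=0$. Thus $\ell=p$ when $q=1$ and $\operatorname{char}K=p$. Suppose that $s=\ell-t\ge2$, and put
$$\mu(r)=\begin{cases}r^2&\text{if }2r\le s,\\ sr-\lfloor s^2/4\rfloor&\text{if }2r\ge s.\end{cases}$$
We prove that, for every $r\ge1$,
$$\operatorname{Tor}_i^A(D_t,K)_a=0\quad\text{if } i<\mu(r)\text{ and }a-i>(r-1)t,$$
$$\operatorname{Tor}_{\mu(r)}^A(D_t,K)_{\mu(r)+rt}\ne0\quad\text{if } m,n\ge\mu(r)+rt.$$
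So for large matrices, the last nonzero row among the columns $0,\dots,i$ of the Betti table is row $t\cdot\max\{r\mid\mu(r)\le i\}$. This is asymptotic to $ti/(\ell-t)$, whereas in the classical characteristic zero case it is $t\lfloor\sqrt i\rfloor$.

The quantum statement is needed even for the commutative consequences. A small prime $p$ is reached by specializing from a root of unity whose order is a large power of $p$. In this way Theorem 5.2 extends Hashimoto's phenomenon to all primes and all sizes of minors.

**The classical situation.** Let $q=1$, so that $A$ is a polynomial ring.

**Theorem 0.1** (Lascoux [17]). *In characteristic zero, $\operatorname{Tor}^A_i(D_t,K)_a=0$ unless $a-i=rt$ for an integer $r\ge0$ with $i\ge r^2$.* ∎

**Theorem 0.2** (Hashimoto [12]). *If $m,n\ge t+4$, the third Betti number of $D_t$ is larger in characteristic $3$ than in characteristic zero.* ∎

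The second Betti number does not depend on the field, by Kurano [16]. Hashimoto and Hayashi [13] began the study of the Betti numbers of the quantum rings and of their dependence on $q$.

For $t=1$ the problem has a topological form [20]. The *chessboard complex* $\mathrm{Ch}_{a,b}$ has as its faces the placements of non-attacking rooks on an $a\times b$ board. Let $x=a-i$ and $y=b-i$ be positive.

**Theorem 0.3.** (a) (Friedman and Hanlon [9]) *$\widetilde H_{i-1}(\mathrm{Ch}_{a,b};\mathbb Q)\neq0$ if and only if $i\ge xy$.*

(b) (Björner, Lovász, Vrećica and Živaljević [3]) *$\widetilde H_{i-1}(\mathrm{Ch}_{a,b};\mathbb Z)=0$ if $i<x+y-1$.* ∎

Shareshian and Wachs [21] showed that (b) is sharp, by producing $3$-torsion. Individual boards have been computed by machine [6], and Jonsson [15] found $p$-torsion for odd $p\le13$ in the related matching complexes. I know of no earlier result that treats all primes. Theorem 5.4 gives the analogue of Theorem 0.3(a) over $\mathbb F_p$ for every odd $p$.

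**The geometric method.** The standard proof of Theorem 0.1, following Kempf and Lascoux [22], expresses the syzygies as cohomology of vector bundles on a Grassmannian and then applies Bott's theorem. The first step survives quantization (Section 2). The second fails when $\ell$ is finite, and the cohomology groups involved are not known.

We therefore replace each cohomology complex by its minimal complex of tilting modules, and study only the top degree of that complex. This is the good filtration dimension of Friedlander and Parshall [8], which Parker [18] computed for regular Weyl modules by translation arguments. The main new step is a bound, valid for singular as well as regular weights, which is precise enough to be attained (Section 3). Section 4 shows that the top tilting term in the extremal case is projective, and so cannot be cancelled in cohomology.

Throughout, $\ell$ is finite. Extending scalars changes no dimensions, so in Sections 1–4 we take $K$ algebraically closed. The relations of $A$ are those of [11], with generators $X_{ij}$. We write $x_+=\max\{x,0\}$, and all congruences are modulo $\ell$.

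## 1. The general setup

Let $G=G_n$ be the quantum group with coordinate algebra $\mathcal O_q(GL_n)$, with generators $T_{ij}$. A $G$-module is a right comodule. The natural module $W$ has basis $z_1,\dots,z_n$ and coaction $z_j\mapsto\sum_kz_k\otimes T_{kj}$. The Borel subgroup $B$ is defined by $T_{ij}=0$ for $i<j$, and the parabolic subgroup $P_k$ by $T_{ij}=0$ for $i\le k<j$. The Levi quotient of $P_k$ is $G_k\times G_{n-k}$.

A *complex* means an object of the bounded derived category of finite dimensional modules. It is *built from* a family of complexes if it is an iterated extension of members of that family.

We label the weight $(w_1,w_2+1,\dots,w_n+n-1)$ by the sequence $w\in\mathbb Z^n$, and write $I(w)$ for the complex obtained from this weight by applying $R\operatorname{Ind}_B^G$. Dominant weights have strictly decreasing labels $v$. The induced module with label $v$ is denoted $\nabla_v$, while $\nabla(\lambda)$ and $T(\lambda)$ denote the induced and indecomposable tilting modules of highest weight $\lambda$. Two sequences are *linked* if they have the same sum and the same multiset of residues.

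**Remark 1.1.** We use the following standard facts. See [14] for $q=1$, and [2, 4, 5, 19] in general. The deformation in [4, 5] has parameter $q^2$ and differs from ours by a cocycle twist, which gives equivalent module categories.

(i) Induction is transitive and commutes with tensoring by $G$-modules. For complexes $X$ over $G_k$ and $Y$ over $G_{n-k}$, put
$$X\circ Y=R\operatorname{Ind}_{P_k}^G\bigl(X\boxtimes(Y\otimes\det{}^k)\bigr).$$
This preserves triangles in each variable, and $I(w')\circ I(w'')=I(w',w'')$.

(ii) If $v$ is strictly decreasing, then $I(v)=\nabla_v$ (Kempf vanishing). If two adjacent entries of $w$ are equal, then $I(w)=0$. In rank $t$ we have $I(1-t,\dots,-1,0)=K[-\binom t2]$ (Serre duality).

(iii) Every module is the direct sum of its components in the linkage classes. Each composition factor of the cohomology of $I(w)$ has a label that is linked to $w$ and dominated by the decreasing rearrangement of $w$ (strong linkage). In particular, all entries of this label are at least $\min w$.

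(iv) Modules with a good filtration are closed under tensor products, and so are tilting modules. We have $\operatorname{Ext}^{>0}(\Delta,\nabla)=0$ for every Weyl module $\Delta$ and induced module $\nabla$. Each complex is represented by a minimal bounded complex of tilting modules. The highest weights occurring in its terms are linked to, and dominated by, highest weights occurring in its cohomology.

(v) Suppose $n\ge b$. Then $W^{\otimes b}$ is projective among polynomial modules of degree $b$, and $\operatorname{Hom}(W^{\otimes b},-)$ is the weight space of weight $(1^b)$. For $n_0\le n$, taking the weight spaces supported in the first $n_0$ coordinates is an exact *truncation* functor from polynomial $G_n$-modules to polynomial $G_{n_0}$-modules. It sends $T(\nu)$ to $T(\nu)$ if $\nu$ has at most $n_0$ parts, and to zero otherwise.

(vi) If $k<\ell$, then $\Lambda^kW$ is a summand of $W^{\otimes k}$. Hence, if a partition $\nu$ has fewer than $\ell$ parts, $T(\nu)$ is a summand of $W^{\otimes|\nu|}$.

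The *height* $h(X)$ of a complex is the largest degree in which its minimal tilting complex is nonzero, with $h(0)=-\infty$.

**Lemma 1.2.** *The height $h(X)$ is the largest $c$ such that $\operatorname{Ext}^c(\Delta,X)\neq0$ for some Weyl module $\Delta$. Moreover:*

(a) *$H^c(X)=0$ for $c>h(X)$.*

(b) *For a triangle $X\to Y\to Z$, we have $h(Y)\le\max\{h(X),h(Z)\}$ and $h(X)\le\max\{h(Y),h(Z)+1\}$.*

(c) *The height does not increase on passing to a summand or on tensoring with a tilting module.*

*Proof.* Let $T^\bullet$ be the minimal tilting complex and $c=h(X)$. The complex $\operatorname{Hom}(\Delta,T^\bullet)$ computes $\operatorname{Ext}^*(\Delta,X)$, which therefore vanishes above degree $c$. If it vanished in degree $c$ for all $\Delta$, then $\operatorname{Ext}^c(T^c,X)=0$, since $T^c$ has a Weyl filtration. The identity of $T^c$ would then lift to $T^{c-1}$, contrary to minimality. Statements (a)–(c) follow from the two descriptions of $h$. ∎

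## 2. Syzygies as induced modules

**Remark 2.1.** (i) The homomorphism
$$\theta_q^*:A\to\mathcal O_q(M_{m,t})\otimes\mathcal O_q(M_{t,n}),\qquad X_{ij}\mapsto\sum_kY_{ik}\otimes Z_{kj},$$
has kernel $\mathcal I_{t+1}$, and its image is the algebra of coinvariants [11, Theorems 2.2 and 4.5]. The algebra $D_t$ has a basis of products of quantum minors, indexed by standard bitableaux independently of $K$ and $q$ ([10]; see [11, Remark 4.2]).

(ii) For chessboard complexes we need a slightly larger class of modules. Fix $e\ge0$, *with $e=0$ unless $t=1$*. If $e=0$, let $M=D_t$. If $t=1$, let
$$M=\bigoplus_{j\ge0}\mathcal O_q(M_{m,1})_j\otimes\mathcal O_q(M_{1,n})_{j+e},$$
a right $A$-module through $\theta_q^*$. The two definitions agree when both apply.

(iii) Both $A$ and $M$ are graded by row weights in $\mathbb Z^m$. The group $G=G_n$ acts through the column indices, and its weights are the column weights. A subscript $a$ denotes total row degree $a$; the column degree of $M_a$ is $a+e$. We assume that $n>t$, since otherwise $M$ is free.

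Put $P=P_t$, and let $W'\subset W$ be the $P$-submodule spanned by $z_{t+1},\dots,z_n$. It is the natural module for $G_{n-t}$. Let $K_e$ be the one dimensional $P$-module of weight $(e,0,\dots,0)$. For $\gamma\in\mathbb N^m$, put $\Lambda^\gamma W'=\Lambda^{\gamma_1}W'\otimes\dots\otimes\Lambda^{\gamma_m}W'$.

**Proposition 2.2.** *If $|\gamma|=a$, there is an isomorphism of $G$-modules*
$$\operatorname{Tor}^A_i(M,K)_\gamma\cong R^{a-i}\operatorname{Ind}_P^G(K_e\otimes\Lambda^\gamma W').$$
*More precisely, the component of row weight $\gamma$ of the bar complex $M\otimes A_+^{\otimes\bullet}$ is isomorphic, in the derived category, to $R\operatorname{Ind}_P^G(K_e\otimes\Lambda^\gamma W')[a]$.*

*Proof.* Let $A'\subset A$ be generated by the last $n-t$ columns, and let $\overline A\cong\mathcal O_q(M_{m,t})$ be the quotient of $A$ by these columns. Both are $P$-equivariant algebras. The substitution $Z_{kj}\mapsto\delta_{kj}$ gives a $P$-equivariant map of right $A$-modules $M\to K_e\otimes\overline A$. We claim that it induces
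$$M\cong R\operatorname{Ind}_P^G(K_e\otimes\overline A).\tag{2.1}$$

For $t=1$, each row weight component of $M$ is a symmetric power of $W$, mapping onto its highest weight space. So (2.1) is Kempf vanishing.

Now let $e=0$. The component $\overline A_\gamma$ is a tensor product of symmetric powers of the natural $G_t$-module. It has a good filtration in which $\nabla(\lambda)$, for $\lambda$ with at most $t$ parts, has multiplicity the Kostka number $K_{\lambda\gamma}$. Hence its higher induction vanishes, and its induced module has dimension $\sum_\lambda K_{\lambda\gamma}\dim\nabla_{G}(\lambda)$. This is also the number of standard bitableaux spanning $(D_t)_\gamma$. The map $A\to\operatorname{Ind}_P^G\overline A\subset\overline A\otimes\mathcal O_q(GL_n)$ is $\theta_q^*$ followed by the embedding $Z_{kj}\mapsto T_{kj}$. Its kernel is $\mathcal I_{t+1}$, and (2.1) follows by comparing dimensions.

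By (2.1) and the tensor identity, the bar complex of $M$ is obtained by applying $R\operatorname{Ind}_P^G$ to the bar complex of $K_e\otimes\overline A$. The PBW basis shows that $A$ is a free left $A'$-module and that $\overline A=K\otimes_{A'}A$. Hence the inclusion
$$(A'_+)^{\otimes\bullet}\longrightarrow\overline A\otimes A_+^{\otimes\bullet}$$
is a $P$-equivariant quasi-isomorphism.

The PBW algebra $A'$ is Koszul. So in degree $a$ the homology of its bar complex is concentrated in homological degree $a$, where it is the intersection of the quadratic relation spaces inside $(A'_1)^{\otimes a}$. Project the part of row weight $\gamma$ onto the tensors whose rows occur in increasing order. The relations within each row show that the image lies in $\Lambda^\gamma W'$. The relation space between two different rows is the graph of an isomorphism between the two orderings, so the projection is injective. Both sides have dimension $\prod_k\binom{n-t}{\gamma_k}$, by the Hilbert series identity for Koszul algebras. Thus this homology is $\Lambda^\gamma W'$. ∎

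## 3. An upper bound for the height

For an integer $u$ and a finite family of integers $v=(v_k)$, define
$$N(u;v)=\sum_{v_k>u}\Bigl\lfloor\frac{v_k-u}{\ell}\Bigr\rfloor+\#\{\text{nonzero residues occurring among the }v_k-u,\ v_k>u\}.$$
Each residue is counted only once, which is what makes the bound sharp. Observe that $N(u;v)$ depends only on the linkage class of the subfamily of entries $v_k\ge u$.

**Lemma 3.1.** *Let $v$ be strictly decreasing. Then $I(u,v)$ is built from complexes $\nabla_{v'}[-c]$ with $c\le N(u;v)$. Here the entries of $v'$ smaller than $u$ are those of $v$, and the entries of $v'$ that are at least $u$ are linked to the entries of $(u,v)$ that are at least $u$.*

*Proof.* Write $v=(v^+,v^-)$, where $v^+$ consists of the entries greater than $u$. Then $I(u,v)=I(u,v^+)\circ\nabla_{v^-}$. By Remark 1.1(iii,iv), $I(u,v^+)$ is built from complexes $\nabla_{v''}[-c]$, where $c\le h(I(u,v^+))$, and $v''$ is linked to $(u,v^+)$ and has all entries at least $u$. Each $\nabla_{v''}\circ\nabla_{v^-}=I(v'',v^-)$ is an induced module or zero, by Remark 1.1(ii). It therefore suffices to prove that
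$$h(I(u,v))\le N(u;v)\qquad\text{when }v=v^+.$$

We prove the lemma, in all ranks at once, by induction on $\max v-u$. If $v^+$ is empty there is nothing to prove.

As a $P_1$-module, $W^*$ has a one dimensional submodule of weight $(-1,0,\dots,0)$, and the quotient is the dual natural module of $G_{n-1}$. The tensor identity and Pieri's rule give a triangle
$$I(u,v)\longrightarrow W^*\otimes I(u+1,v)\longrightarrow Z.$$
Here $Z$ is built from the complexes $I(u+1,v^{(k)})$, where $v^{(k)}$ is obtained by lowering $v_k$ by one and is strictly decreasing. Project this triangle to the linkage class of $(u,v)$. Only the terms with $v_k\equiv u+1$ survive. By Lemma 1.2 and induction,
$$h(I(u,v))\le\max\bigl\{N(u+1;v),\ N(u+1;v^{(k)})+1\ \bigm|\ v_k\equiv u+1\bigr\}.\tag{3.1}$$

Let $n_0$ and $n_1$ count the entries of $v$ congruent to $u$ and to $u+1$, respectively. Directly from the definition,
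$$N(u+1;v)=N(u;v)-n_0+\min\{n_0,1\}-\min\{n_1,1\}\le N(u;v)-\min\{n_1,1\}.$$
Suppose $v_k\equiv u+1$, so that $n_1\ge1$. If $v_k=u+1$, lowering it does not change $N(u+1;v)$. Otherwise, lowering it reduces one integer part by one and creates at most one new residue. In both cases
$$N(u+1;v^{(k)})\le N(u+1;v)\le N(u;v)-1.$$
So the right side of (3.1) is at most $N(u;v)$. ∎

From now until the end of Section 4, assume that $s=\ell-t\ge2$. For positive integers $x,y$, define
$$\mu_s(x,y)=xy-\max\{(x-\alpha)_+(y-\beta)_+\mid\alpha,\beta\ge1,\ \alpha+\beta=s\}.$$
This is the least number of cells of an $x\times y$ rectangle covered by its first $\alpha$ rows and first $\beta$ columns, for such $\alpha,\beta$. It is therefore symmetric and nondecreasing in $x$ and $y$. The function $\mu(r)$ of the introduction is $\mu_s(r,r)$.

**Remark 3.2.** Put
$$f(r,\alpha)=\ell(r-\alpha)+\alpha(\alpha+t+e),\qquad a_r=rt+\mu_s(r,r+e).$$
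With $x=r$, $y=r+e$ and $\beta=s-\alpha$, expansion gives $f(r,\alpha)=rt+xy-(x-\alpha)(y-\beta)$. Consequently
$$a_r=\min\{f(r,\alpha)\mid1\le\alpha\le\min\{r,s-1\}\}.\tag{3.2}$$
Indeed, if $r\le s-1$, then $\alpha=r$ is allowed and makes the product zero, so taking positive parts does not change its maximum. If $r\ge s$, both factors are always positive. The sequence $a_r$ is strictly increasing.

**Proposition 3.3.** *Let $\lambda$ be a partition with at most $n-t$ parts, and put $Y_\lambda=R\operatorname{Ind}_P^G(K_e\boxtimes\nabla(\lambda))$. If $r\ge1$ and $h(Y_\lambda)>(r-1)t$, then $|\lambda|\ge a_r$.*

*Proof.* Put $v_k=\lambda_k-k-t+1-e$. Up to a power of the determinant, which does not affect heights,
$$Y_\lambda=I(0,-1,\dots,1-t,\,v)=I(1-t,\dots,-1,0,\,v)\bigl[\tbinom t2\bigr].\tag{3.3}$$
The second equality is Remark 1.1(i,ii).

Compute the last complex by adjoining the entries $0,-1,\dots,1-t$ one at a time, applying Lemma 3.1 at each step. Just before $-j$ is adjoined, consider any label that has arisen. Its entries that are at least $-j$ are linked to the corresponding entries of the family $(0,\dots,1-j,v)$. Hence this step increases the height by at most
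$$N_j=N\bigl(-j;(0,\dots,1-j,v)\bigr).$$

Write the positive entries of $v$ as $v_k=\ell g_k+c_k$ with $1\le c_k\le\ell$. In $N_j$, the entries $0,\dots,1-j$ supply the residues $1,\dots,j$, and the nonpositive entries of $v$ supply nothing further. Thus
$$N_j=j+\sum_kg_k+\#\{\text{distinct values }c_k<\ell-j\}+\#\{k\mid c_k\ge\ell-j\}.$$
Let $\alpha$ be the number of distinct values $c_k\le s$, let $\delta$ be the number of indices with $c_k>s$, and put
$$r'=\sum_kg_k+\alpha+\delta.$$
Since $j<t$, we have $N_j\le j+r'$. Summing over $j$ and using (3.3) gives $h(Y_\lambda)\le tr'$. Hence $r'\ge r$.

We now estimate $|\lambda|$, using $\lambda_k=\ell g_k+(c_k+k+t-1+e)$. Choose $\alpha$ indices with distinct values $c_k\le s$. Their bracketed terms total at least $\alpha(\alpha+1)+\alpha(t-1+e)$. An index with $c_k>s$ has bracketed term at least $\ell+1+e$. Therefore
$$|\lambda|\ge f(r',\alpha)+\delta(1+e),\qquad0\le\alpha\le\min\{r',s\}.$$
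If $\alpha=0$, then $\delta\ge1$, because $v$ has a positive entry. In this case $|\lambda|\ge\ell r'+1+e\ge f(r',1)$. If $\alpha=s$, then $f(r',s)-f(r',s-1)=s-1+e\ge0$. So in all cases (3.2) gives $|\lambda|\ge a_{r'}\ge a_r$. ∎

## 4. The maximal degrees of the syzygies

We first bound heights from below in small rank. The following lemma is a version of the familiar wall-crossing calculation (compare [18]). Its proof uses Andersen's quotient by negligible tilting modules [1].

**Lemma 4.1.** *Suppose that $n<\ell$ and that the entries of $w\in\mathbb Z^n$ are pairwise incongruent. Then*
$$h(I(w))\ge c(w):=\sum_{i<j}\Bigl\lceil\frac{w_j-w_i}{\ell}\Bigr\rceil.$$

*Proof.* The tilting modules form a ribbon category. Its semisimplification is an additive monoidal functor to a semisimple category, which kills exactly the indecomposables of quantum dimension zero [1, 7]. Applying it to tilting complexes gives a triangulated monoidal functor $\Phi$. Let $\sigma(w)$ be the set of degrees in which $\Phi I(w)$ has nonzero cohomology. It suffices to show that $\sigma(w)=\{c(w)\}$.

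The quantum dimension of $\nabla_v$ is $\prod_{i<j}[v_i-v_j]/[j-i]$, where $[k]$ is the balanced quantum integer. The denominators are nonzero because $n<\ell$. Hence $\Phi$ kills every linkage class with a repeated residue.

For $\rho\in\mathbb Z/\ell$, let $\tau_\rho$ be the permutation of $\mathbb Z$ that raises the integers congruent to $\rho$ by one and lowers those congruent to $\rho+1$ by one. These permutations generate the affine symmetric group. Since $n<\ell$, this group acts transitively on the sequences of $n$ pairwise incongruent integers. For $w=(0,-1,\dots,1-n)$ we have $I(w)=K$ and $c(w)=0$. So it is enough to show that the set $\sigma(w)-c(w)$ is unchanged by each $\tau_\rho$.

Let $\varepsilon_k$ be the standard basis vectors of $\mathbb Z^n$. The $B$-module filtration of $W$ shows that $W\otimes I(w)$ is built from the $I(w+\varepsilon_k)$, with larger $k$ occurring as subobjects. Likewise $W^*\otimes I(w)$ is built from the $I(w-\varepsilon_k)$.

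Suppose that $\tau_\rho$ moves one entry, interchanging $w$ and $w+\varepsilon_k$. Projecting to linkage classes shows that $I(w+\varepsilon_k)$ is a summand of $W\otimes I(w)$, and that $I(w)$ is a summand of $W^*\otimes I(w+\varepsilon_k)$. Thus $\sigma$ is unchanged. So is $c$, since no difference of entries reaches a multiple of $\ell$.

Suppose that $\tau_\rho$ moves two entries. Then it interchanges $w^0+\varepsilon_i$ and $w^0+\varepsilon_j$, where $i<j$ and $w^0_i\equiv w^0_j\equiv\rho$, and no other entry of $w^0$ is congruent to $\rho$ or $\rho+1$. Projection gives a triangle
$$I(w^0+\varepsilon_j)\longrightarrow Y\longrightarrow I(w^0+\varepsilon_i),$$
where $Y$ is a summand of $W\otimes I(w^0)$. As $\Phi I(w^0)=0$, we get $\Phi Y=0$, whence $\sigma(w^0+\varepsilon_j)=\sigma(w^0+\varepsilon_i)+1$. Also $c(w^0+\varepsilon_j)=c(w^0+\varepsilon_i)+1$, the change coming from the pair $(i,j)$. ∎

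Fix $r\ge1$, put $a=a_r$, and let
$$C_n=R\operatorname{Ind}_P^{G_n}\bigl(K_e\otimes(W')^{\otimes a}\bigr).$$
By Proposition 2.2, this is a shift of the component of row weight $(1^a)$ of the bar complex.

**Proposition 4.2.** *If $n\ge a+e$, then $H^{rt}(C_n)$ has a nonzero weight space of weight $(1^{a+e})$.*

*Proof.* Choose $\alpha$ attaining the minimum in (3.2), and put $n_0=t+\alpha$. Then $n_0<\ell$ and $n_0\le a$.

Start with the integers $1,\dots,\alpha$, and perform $r-\alpha$ times the operation of adding $\ell$ to the smallest one. Let $v_1>\dots>v_\alpha$ be the result. These integers have residues $1,\dots,\alpha$, their differences are less than $\ell$, and $\sum_k\lceil v_k/\ell\rceil=r$. The partition given by $\lambda_k=v_k+k+t-1+e$ has size $f(r,\alpha)=a$.

Work first in rank $n_0$, where $W'$ has dimension $\alpha$. The weight $\lambda$ is minimal in its linkage class for $G_\alpha$. So $\nabla(\lambda)=T(\lambda)$, and this is a summand of $(W')^{\otimes a}$ by Remark 1.1(vi). Hence, up to a power of the determinant, $C_{n_0}$ has the summand $I(w)$, where $w=(0,-1,\dots,1-t,v)$. The entries of $w$ are pairwise incongruent, and
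$$c(w)=\sum_{k=1}^\alpha\sum_{j=0}^{t-1}\Bigl\lceil\frac{v_k+j}\ell\Bigr\rceil=rt.$$
By Lemma 4.1, $h(C_{n_0})\ge rt$.

Now let $n\ge a+e$, and let $T^\bullet$ be the minimal tilting complex of $C_n$. Its terms are polynomial of degree $a+e$. The module $(W')^{\otimes a}$ has a good filtration and $a<a_{r+1}$. So Proposition 3.3 shows that $T^c=0$ for $c>rt$.

Truncating the bar complex to the first $n_0$ columns gives the bar complex for $m\times n_0$ matrices (see [11, Remark 2.1(ii)]). Therefore the truncation of $T^\bullet$ is a tilting complex representing $C_{n_0}$, and its term in degree $rt$ must be nonzero. Thus $T^{rt}$ has a summand $T(\nu)$, where $\nu$ has at most $n_0<\ell$ parts. By Remark 1.1(v,vi), $T(\nu)$ is a summand of $W^{\otimes(a+e)}$ and is a projective polynomial module.

Suppose that the stated weight space were zero. Then $\operatorname{Hom}(T(\nu),H^{rt}(C_n))=0$, so the inclusion $T(\nu)\to T^{rt}$ would land in the image of the differential. By projectivity it would lift to $T^{rt-1}$, contradicting the minimality of $T^\bullet$. ∎

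**Theorem 4.3.** *Let $K$ be any field, and suppose that $q\in K^\times$ has finite quantum characteristic $\ell\ge t+2$. Let $M$ and $e$ be as in Remark 2.1; in particular, $M$ may be the algebra of coinvariants $D_t$, with $e=0$. For $r\ge1$, put $\mu=\mu_{\ell-t}(r,r+e)$ and $a_r=\mu+rt$.*

(a) *For all $m$ and $n$, we have $\operatorname{Tor}_i^A(M,K)_a=0$ whenever $i<\mu$ and $a-i>(r-1)t$.*

(b) *If $m\ge a_r$ and $n\ge a_r+e$, then $\operatorname{Tor}_\mu^A(M,K)_{a_r}\ne0$. More precisely, its component of row weight $(1^{a_r})$ and column weight $(1^{a_r+e})$ is nonzero.*

*Proof.* (a) Suppose that the group is nonzero and that $a-i>(r-1)t$. Put $r'=\lceil(a-i)/t\rceil\ge r$. Each $\Lambda^\gamma W'$ with $|\gamma|=a$ has a good filtration whose factors are $\nabla(\lambda)$ with $|\lambda|=a$. By Proposition 2.2 and Lemma 1.2, some such $\lambda$ has $h(Y_\lambda)\ge a-i>(r'-1)t$. Proposition 3.3 gives $a\ge a_{r'}$. Hence
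$$i\ge a-r't\ge\mu_{\ell-t}(r',r'+e)\ge\mu.$$

(b) Combine Propositions 2.2 and 4.2. ∎

## 5. Determinantal rings and chessboard complexes in positive characteristic

In this section $\operatorname{char}K=p>0$ and $q=1$. Theorem 4.3 applies directly when $p\ge t+2$. The following lemma reaches the remaining primes.

**Lemma 5.1.** *Part (b) of Theorem 4.3 holds for $q=1$ in characteristic $p$, with $\ell$ taken to be any power of $p$ such that $\ell\ge t+2$.*

*Proof.* Choose a complex root of unity $\zeta$ of $p$-power order such that $\zeta^2$ has order $\ell$. Let $\mathcal O$ be the localization of $\mathbb Z[\zeta]$ at the prime above $p$. This is a discrete valuation ring with residue field $\mathbb F_p$, in which $\zeta$ reduces to $1$.

Define $A$ and $M$ over $\mathcal O$, with $q=\zeta$. Each homogeneous component has the same dimension over $\mathbb Q(\zeta)$ as over $\mathbb F_p$, by Remark 2.1, and so is free. The bar complex in a given row and column weight is therefore a finite complex of free $\mathcal O$-modules of finite rank. The dimensions of its homology groups over $\mathbb F_p$ are at least those over $\mathbb Q(\zeta)$, where Theorem 4.3 applies. ∎

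**Theorem 5.2.** *For every prime $p$ and every $t\ge1$, and all sufficiently large $m,n$, the Betti numbers of the ideal of $(t+1)\times(t+1)$ minors of a generic $m\times n$ matrix in characteristic $p$ differ from those in characteristic zero.*

*Explicitly, let $\ell\ge t+2$ be a power of $p$, let $s=\ell-t$, and let $2r\ge s+2$. Put $i=sr-\lfloor s^2/4\rfloor$. If $m,n\ge i+rt$, then $\operatorname{Tor}_i^A(D_t,K)_{i+rt}$ is nonzero in characteristic $p$ and zero in characteristic zero.*

*Proof.* Here $i=\mu_s(r,r)<r^2$. Apply Lemma 5.1 and Theorem 0.1. No graded Betti number can decrease on reduction modulo $p$, so the $i$th total Betti numbers differ as well. ∎

For example, whenever $t+2$ is a power of $p$, there is a third syzygy of degree $2t+3$. For $t=1$ this is Hashimoto's example.

We turn to chessboard complexes. Write $H_i(a,b)=\widetilde H_{i-1}(\mathrm{Ch}_{a,b};K)$, so that $i$ counts rooks. Let $t=1$ and $e=b-a\ge0$. The component of weight $(1^a;1^b)$ of the Koszul complex of $M$ has a basis indexed by rook placements, and is the augmented chain complex of $\mathrm{Ch}_{a,b}$ (see [20]). Thus
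$$H_i(a,b)\cong\operatorname{Tor}_i^A(M,K)_{(1^a;1^b)}.\tag{5.1}$$
The homotopy in the next proof is of the kind underlying the Laplacian calculation of [9].

**Lemma 5.3.** *If $b\ge1$ and $H_i(a,b)\ne0$, then $H_{i+1}(a+1,b+1)\neq0$.*

*Proof.* Consider the long exact sequence of the subcomplex of $\mathrm{Ch}_{a+1,b+1}$ in which the last row is empty. It shows that $H_{i+1}(a+1,b+1)$ maps onto the kernel of
$$\partial:\bigoplus_{c=1}^{b+1}H_i(\text{the }a\times(b+1)\text{ board with column }c\text{ deleted})\longrightarrow H_i(a,b+1),$$
the sum of the maps induced by inclusion.

Let $\xi$ be a cycle on the first $b$ columns that represents a nonzero class. For $c\le b$, let $\xi_c$ be its image under the transposition of columns $c$ and $b+1$. Let $\xi'$ be the sum of all ways of moving one rook of $\xi$ along its row to column $b+1$. Then
$$\sum_{c\le b}\xi_c=(b-i)\xi+\xi'.$$
Let $\eta$ be the sum of all ways of adjoining to $\xi$, as first vertex, a rook in column $b+1$ and an unoccupied row. The boundary of $\eta$ is $(a-i)\xi+\xi'$. Hence $(\xi_1,\dots,\xi_b,(a-b)\xi)$ gives an element of $\ker\partial$. It is nonzero, because $\xi_1$ represents a nonzero class. ∎

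**Theorem 5.4.** *Suppose that $x=a-i$ and $y=b-i$ are positive.*

(a) *If $p$ is odd, then $\widetilde H_{i-1}(\mathrm{Ch}_{a,b};\mathbb F_p)\ne0$ if and only if*
$$i\ \ge\ xy-\max\{(x-\alpha)_+(y-\beta)_+\mid\alpha,\beta\ge1,\ \alpha+\beta=p-1\}.$$

(b) *If $i\ge\mu_3(x,y)$, then $\widetilde H_{i-1}(\mathrm{Ch}_{a,b};\mathbb F_2)\ne0$.*

*Proof.* By symmetry we may assume $x\le y$. Take $t=1$, $r=x$ and $e=y-x$, and use (5.1). For odd $p$, Theorem 4.3 with $\ell=p$ gives vanishing for $i<\mu_{p-1}(x,y)$ and nonvanishing for $i=\mu_{p-1}(x,y)$. For $p=2$, Lemma 5.1 with $\ell=4$ gives nonvanishing for $i=\mu_3(x,y)$. In both cases Lemma 5.3 gives nonvanishing for all larger $i$, with $x$ and $y$ fixed. ∎

Taking $a=b$ gives the complete shape of the Betti table of the ideal of $2\times2$ minors in odd characteristic. For $r\ge1$, the group $\operatorname{Tor}_i^A(D_1,K)_{i+r}$ is nonzero for large $m,n$ exactly when $i\ge\mu_{p-1}(r,r)$.

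**Corollary 5.5.** *Every prime occurs as torsion in the integral homology of a chessboard complex. For odd $p$, the group $\widetilde H_{2p-4}(\mathrm{Ch}_{2p-1,\,3p-4};\mathbb Z)$ is finite of order divisible by $p$. The group $\widetilde H_4(\mathrm{Ch}_{7,8};\mathbb Z)$ is finite of even order.*

*Proof.* Take $(x,y)=(2,p-1)$ for odd $p$, and $(x,y)=(2,3)$ for $p=2$, with $i=xy-1$. The group $\widetilde H_{i-1}$ is finite by Theorem 0.3(a), and the homology with coefficients in $\mathbb F_p$ is nonzero in this degree by Theorem 5.4. That homology vanishes in degree $i-2$, by Theorem 5.4(a) for odd $p$ and by Theorem 0.3(b) for $p=2$. The universal coefficient theorem finishes the proof. ∎

**Remark 5.6.** When $p\le t+1$, Lemma 5.1 produces syzygies, but we have not shown that they are of maximal degree. In particular, we have not proved that the bound in Theorem 5.4(b) is sharp. The values of the nonzero Betti numbers also remain undetermined.
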